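\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\KL}{\mathcal{D}_{\mathrm{KL}}}
\newcommand{\GapLP}{\textsc{GapLP}}
\newcommand{\qRNC}{\mathsf{quasi\text{-}RNC}}

\title{Isotropy and Adaptivity: Sampling and Counting\\ Matroid Bases Is Inherently Sequential}
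\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basis of a matroid, even one of maximum weight, can be found with a single round of parallel rank queries. We show that a \emph{random} basis cannot be found in polylogarithmically many rounds. Every algorithm that makes polynomially many rank queries needs $\Omega((n/\log n)^{1/15})$ adaptive rounds to sample approximately from the uniform distribution on the bases of an $n$-element matroid, or to count the bases approximately. This holds in exact isotropic position, with every marginal equal to $1/2$. With $n^{o(1)}$ rounds, the number of bases cannot even be estimated within a factor of $\exp(n^{1-\epsilon})$.

The obstruction persists when the matroid is given explicitly. We reduce linear programming with inverse polynomial accuracy to sampling, and to coarsely counting, the bases of a binary matroid. It follows that neither task has an algorithm of polylogarithmic depth and quasi-polynomial work, unless every problem in $\mathsf{P}$ has one. Both results come from a family of matroids whose bases are cut out by a chain of $\ell_1$ balls, and whose entropy encodes a convex program.
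\end{abstract}

\section{Introduction}\label{sec:intro}

For continuous problems of convex type, polynomial time algorithms come with known limits on parallelism. Minimizing a convex function takes polynomially many rounds of oracle queries \cite{Nem94}, and linear programming is $\mathsf{P}$-complete \cite{DLR79}. Distributions with a log-concave generating polynomial are the discrete counterpart of log-concave densities, and they share much of the algorithmic theory: rapid mixing \cite{ALOV19,CGM19,ALOVV21}, and acceleration through isotropic position \cite{AD20,ALV22}. We show that they share the limits on parallelism too, already in their central example, the uniform distribution on the bases of a matroid.

Let $M$ be a matroid of rank $k$ on $[n]=\{1,\dots,n\}$. The \emph{sampling} problem asks for an approximately uniform basis of $M$, and the \emph{counting} problem asks for an estimate of the number $Z(M)$ of bases. Both are solved by the down-up walk \cite{ALOV19}, which repeatedly drops a random element of the current basis and completes the rest to a random basis. The walk mixes in $O(k\log k)$ steps \cite{ALOVV21}. Anari and Derezi\'nski \cite{AD20} call $M$ \emph{isotropic} if all elements have the same probability of belonging to a random basis. They showed that isotropy all but removes the dependence of the sampling time on $n$, and used this to count bases within a factor of $1+\epsilon$ in time $(n+\epsilon^{-2})\operatorname{poly}(k,\log n)$.

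These algorithms still take at least $k$ steps one after another, and it is natural to suspect that this can be avoided. Search is perfectly parallel: sort the elements by weight, ask for the ranks of all prefixes at once, and keep the elements at which the rank increases \cite{KUW88}. The best understood distributions with log-concave generating polynomials, random spanning trees and determinantal point processes, can be sampled in polylogarithmic parallel time \cite{Ten95,AHSS21,AHLVXY23,ACV24}. So we ask:
\begin{quote}
Can matroid bases be sampled and counted in polylogarithmic parallel time? Can they at least when the matroid is isotropic?
\end{quote}
The answer to both questions is no. Our main result is unconditional, and it allows the algorithm a rank oracle and unlimited computation.

\begin{theorem}\label{thm:main}
There is a constant $\alpha>0$ with the following property. Let $n$ be even, let $Q\geq n$, and let
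\[ 1\leq T\leq \alpha\,(n/\log Q)^{1/15}. \]
Consider any randomized algorithm that makes at most $Q$ rank queries, in $T$ adaptive rounds, to a matroid on $[n]$.
\begin{enumerate}
\item[(a)] If it outputs a set, then for some isotropic matroid of rank $n/2$ the output is at total variation distance at least $1-1/Q$ from a uniformly random basis.
\item[(b)] If it outputs a number, then for some isotropic matroid $M$ of rank $n/2$, with probability at least $1/2-1/Q$ the output differs from $Z(M)$ by a factor larger than $\exp(\alpha n/T^{13})$.
\end{enumerate}
\end{theorem}

Thus finding a basis takes one round, while sampling one takes $n^{\Theta(1)}$ rounds. All marginals of the hard instances are exactly $1/2$, so knowing them is of no use. The number of rounds remains polynomial even with $\exp(n^{0.99})$ queries. To our knowledge, no superconstant lower bound on the number of rounds was known for either problem with a rank oracle.

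An oracle bound leaves open the possibility that matroids given by matrices are easier, since linear algebra parallelizes well. Our second result addresses this. Write $\qRNC$ for the class of problems that have bounded-error randomized algorithms of polylogarithmic depth and quasi-polynomial work.

\begin{theorem}\label{thm:binary}
Fix $\epsilon>0$. Suppose that a randomized algorithm of polylogarithmic depth and quasi-polynomial work, given a matrix over $\F_2$ with $n$ columns, does one of the following for the matroid of the columns:
\begin{enumerate}
\item[(a)] it samples a uniformly random basis within total variation distance $1/2$, or
\item[(b)] with probability $2/3$, it estimates the number of bases within a factor of $\exp(n^{1-\epsilon})$.
\end{enumerate}
Then $\mathsf{P}\subseteq\qRNC$.
\end{theorem}

One of the applications that motivate counting in matroids is the reliability of codes against erasures \cite{AD20}. It inherits the hardness.

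\begin{corollary}\label{cor:codes}
Erase each position of a binary linear code independently with probability $1/2$. Unless $\mathsf{P}\subseteq\qRNC$, no randomized algorithm of polylogarithmic depth and quasi-polynomial work estimates, within a factor of $2$, the probability that the erasures can be corrected.
\end{corollary}

We do not claim that the exponent $1/15$ is optimal; the down-up walk gives an upper bound of $O(n\log n)$ rounds. The reduction behind Theorem~\ref{thm:binary} has polynomial size when it starts from a linear program, but quasi-polynomial size when it starts from a circuit, so it does not give $\mathsf{P}$-hardness under logarithmic space reductions. Our results say nothing about random forests of a graph.

\subsection{Related Work}

The question of whether sampling parallelizes as well as search goes back to Mulmuley, Vazirani, and Vazirani \cite{MVV87}, who raised it for perfect matchings. Teng \cite{Ten95} gave evidence against parallel simulation of the standard Markov chain for that problem. This concerns a particular algorithm rather than the sampling problem, as Miao and Yin \cite{MY26} also point out. Positive results are known when a weighted counting oracle is available \cite{AHLVXY23,ACV24} and under Dobrushin-type conditions \cite{LY22}. On the sequential side, approximate counting has recently been extended to the common bases of two matroids \cite{OAI26,CL26}.

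The closest lower bounds are the following. Karp, Upfal, and Wigderson \cite{KUW88} showed that finding a basis takes $\tilde\Omega(n^{1/3})$ rounds with the weaker \emph{independence} oracle. Chakrabarty, Chen, and Khanna \cite{CCK21} proved the same bound for the \emph{intersection} of two matroids with rank oracles. Anari, Gao, and Rubinstein \cite{AGR24} proved it for sampling from arbitrary distributions on the hypercube with a counting oracle. In all three cases it is already hard to find one solution. In our setting a solution is available after one round, so the hardness must come from the probabilities alone. For continuous distributions, see \cite{ZWS25} for round lower bounds and \cite{Tal19} for separations between sampling and optimization.

Several of our tools are borrowed. Hiding a sequence of random structures, of which each round exposes one, is the method of \cite{KUW88,Nem94,CCK21}. The way our hidden constraints are linked follows Nesterov's tridiagonal worst-case quadratic \cite{Nes04}. Our matroids generalize nested matroids, which are also used in \cite{CCK21}, and their binary version is a form of random linear network coding \cite{Ho06}. The passage from circuits to linear programs in Section~\ref{sec:circuits} uses the sum-check protocol \cite{LFKN92} in the manner of \cite{FL93,GKR15}; we include it for completeness and claim no novelty for it.

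\subsection{Techniques}

Split the ground set into large blocks, and let $u_i$ be the number of elements chosen from block $i$ minus half the size of the block. We consider the sets of size $n/2$ that satisfy constraints $\|u-w_j\|_1\leq R_j$. If the centers $w_j$ form a chain in the coordinatewise order, these sets are the bases of a matroid, and a rank query reveals only the largest violation of a constraint.

The chain condition looks restrictive. However, the $u_i$ typically fluctuate on a scale much larger than the distances between the centers, and then
\[ \|u-w_j\|_1\approx\|u\|_1-\langle w_j,\sgn(u)\rangle. \]
The first term is common to all constraints. The second is an essentially arbitrary linear form in the signs of $u$, since any list of vectors becomes a chain after adding multiples of the all-ones vector. The same sign can therefore appear in many constraints, and maximizing entropy amounts to solving a general convex program. This gives Theorem~\ref{thm:binary}.

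Theorem~\ref{thm:main} needs more care, because a query may put all $u_i$ close to the centers, where the approximation fails. We place each secret center between two public centers that differ by at most one in every coordinate. The distance to the secret center is then \emph{exactly} the average of two public distances plus a secret linear form, for every query. The secret constraint stays invisible until a query correlates with that form. Consecutive constraints share half of their secret. This passes a bias along the chain in a random basis, while an algorithm advances only one link per round.

\section{Preliminaries}\label{sec:prelims}

Logarithms are natural, $\bar S$ is the complement of $S$, and vectors are compared coordinatewise. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute unless stated otherwise.

\begin{lemma}[Hoeffding \cite{Hoe63}]\label{lem:hoeffding}
Let $t>0$.
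\begin{enumerate}
\item[(a)] If $X$ is a sum of at most $N$ independent variables, each confined to an interval of length $1$, then $\Prob[X\leq \E X-t]\leq e^{-2t^2/N}$.
\item[(b)] If $X$ is the sum of a fixed number of draws without replacement from $N/2$ copies of $+1$ and $N/2$ copies of $-1$, then $\Prob[X\geq t]=\Prob[X\leq -t]\leq e^{-t^2/(2N)}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[{\cite[Chapter 11]{CT06}}]\label{lem:types}
Let $\sigma$ be the empirical distribution of a sequence of length $N$ over an alphabet of size $q$. At least $(N+1)^{-q}\exp(-N\sum_x\sigma(x)\log\sigma(x))$ such sequences have empirical distribution $\sigma$.
\end{lemma}

For an integer $c\geq1$, let $\pi(x)=4^{-c}\binom{2c}{c+x}$ be the centered binomial distribution on $\{-c,\dots,c\}$. It is symmetric, has variance $c/2$, and satisfies $\pi(x)\leq1/\sqrt c$.

\subsection{Matroids and Parallel Algorithms}

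A set function is the rank function of a matroid if and only if it is submodular, vanishes on $\emptyset$, and increases by $0$ or $1$ when an element is added. In one \emph{round}, an algorithm chooses a list of sets, depending on its coins and on earlier answers, and receives all their ranks.

For explicit inputs we use the randomized PRAM, where depth is parallel time and work is the total number of operations. The following take polylogarithmic depth and polynomial work: iterated sums and products of integers, division \cite{BCH86}, approximation of $\exp$ and $\log$ on polynomially bounded ranges, iterated matrix products, and rank over $\F_2$ \cite{Mul87}.

\section{Matroids from Chains of Balls}\label{sec:balls}

Let the ground set $E$ be a disjoint union of \emph{blocks} $E_i$, $i\in I$, of size $2c$ each, and put $k=|E|/2$. For $S\subseteq E$ and $w\in\Z^I$ define
\[ u_i(S)=|S\cap E_i|-c,\qquad d_w(S)=\|u(S)-w\|_1. \]
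Note that $\sum_iu_i(S)=|S|-k$ and $d_w(\bar S)=d_{-w}(S)$.

\begin{definition}
A \emph{chain of balls} consists of centers $w_1\leq\dots\leq w_m$ in $\{-c,\dots,c\}^I$ and integer radii $R_j\equiv\sum_iw_{j,i}\pmod2$. Its family of sets is
\[ \Bc=\{S\subseteq E\ :\ |S|=k\text{ and }d_{w_j}(S)\leq R_j\text{ for all }j\}. \]
\end{definition}

\begin{lemma}\label{lem:matroid}
If $\Bc$ is nonempty, then it is the family of bases of a matroid whose rank function is
\[ \rank(S)=\frac{|S|+k-\dist(S)}2,\qquad \dist(S):=\max\Big\{\big||S|-k\big|,\ \max_j\big(d_{w_j}(S)-R_j\big)\Big\}. \]
\end{lemma}
\begin{proof}
We have $\pm(|S|-k)=d_{\mp c\1}(S)-k$. After adding the two centers $\mp c\1$ at the ends of the chain, with radius $k$, we may therefore write $\dist=\max_j(d_{w_j}-R_j)$.

For centers $w\leq w'$ and any sets $S,S'$,
\begin{equation}\label{eq:uncross}
d_w(S)+d_{w'}(S')\leq d_w(S\cup S')+d_{w'}(S\cap S').
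\end{equation}
Indeed, in block $i$ the numbers $u_i(S)-w_i$ and $u_i(S')-w_i'$ have the same sum as $u_i(S\cup S')-w_i$ and $u_i(S\cap S')-w_i'$, and the third number is the largest of the four. Convexity of the absolute value gives \eqref{eq:uncross}. Any two centers are comparable, so we may apply \eqref{eq:uncross} to the centers attaining $\dist(S)$ and $\dist(S')$. This shows that $\dist$ is supermodular and $\rank$ is submodular.

Each $d_{w_j}(S)-R_j$ has the parity of $|S|-k$ and changes by $\pm1$ when an element is added. Hence $\dist$ changes by $\pm1$, and $\rank$ increases by $0$ or $1$. The sets $\emptyset$ and $E$ are $k$ steps away from a member of $\Bc$, where $\dist$ vanishes, so $\dist(\emptyset)=\dist(E)=k$. Thus $\rank(\emptyset)=0$ and $\rank(E)=k$. The bases are the $k$-sets with $\dist=0$.
\end{proof}

This matroid need not be binary. The next lemma gives a binary matroid that keeps, in expectation, a constant fraction of the bases that are not too close to the boundary.

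\begin{lemma}\label{lem:binary}
Consider a chain of $m\leq2^{|I|}/5$ balls in which $\theta_j:=(R_j-\sum_iw_{j,i})/2$ is nonnegative for all $j$. With polylogarithmic depth and work polynomial in $|E|+m+\max_j\theta_j$, one can generate a random matrix $\Phi\in\F_2^{k\times E}$ such that for every $k$-set $S$:
\begin{enumerate}
\item[(a)] if the columns indexed by $S$ are independent, then $S\in\Bc$;
\item[(b)] if $d_{w_j}(S)\leq R_j-4|I|$ for all $j$, then these columns are independent with probability at least $1/5$.
\end{enumerate}
\end{lemma}
\begin{proof}
All random matrices below are uniform over $\F_2$ and independent. For each block choose a random $2c\times2c$ matrix. Let $G_j$ be the block diagonal matrix whose $i$th block consists of the first $c+w_{j,i}$ rows of the $i$th random matrix. Let $H_j$ be random with $\theta_j$ rows, and let $H_0$ be random with $k$ rows. Set
\[ \Phi_{m+1}=\mathrm{Id},\qquad \Phi_j=\begin{pmatrix}G_j\\ H_j\Phi_{j+1}\end{pmatrix}\quad(j=m,\dots,1),\qquad \Phi=H_0\Phi_1. \]
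For $j<m$ the rows of $G_j$ are among the rows of $G_{j+1}$. So each $\Phi_j$ is a left multiple of $\Phi_{j+1}$, and $\Phi$ is an iterated product of explicit matrices.

Fix a $k$-set $S$ and put $o_j=\sum_i\max\{0,u_i(S)-w_{j,i}\}$. From $|t|=2\max\{0,t\}-t$ we get $R_j-d_{w_j}(S)=2(\theta_j-o_j)$. Let $\mathcal K_j$ be the kernel of $G_j$ on $\F_2^S$. Counting rows and columns in each block gives $\dim\mathcal K_j\geq o_j$.

If $\Phi$ is injective on $\F_2^S$, then so is $\Phi_j$, which maps $\mathcal K_j$ into a space of dimension $\theta_j$. Hence $o_j\leq\theta_j$ for all $j$, proving (a).

For (b) we have $\theta_j-o_j\geq2|I|$. If $\Phi_{j+1}$ is injective on $\F_2^S$ and $\Phi_j$ is not, then some $x\in\mathcal K_j$ has $\Phi_{j+1}x\neq0$ and $H_j\Phi_{j+1}x=0$. Since $H_j$ is independent of $G_j$ and $\Phi_{j+1}$, this has probability at most
\[ 2^{-\theta_j}\,\E|\mathcal K_j|\leq2^{-\theta_j}\prod_i\big(1+2^{u_i(S)-w_{j,i}}\big)\leq2^{|I|+o_j-\theta_j}\leq2^{-|I|}. \]
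So $\Phi_1$ is injective on $\F_2^S$ with probability at least $4/5$. In that case the columns of $\Phi$ indexed by $S$ form a uniformly random $k\times k$ matrix, which is invertible with probability greater than $1/4$.
\end{proof}

\section{Round Lower Bound under Isotropy}\label{sec:rounds}

This section proves Theorem~\ref{thm:main}. Let $K\geq1$ be an absolute integer constant, fixed in Lemma~\ref{lem:means}, and put
\[ L=2T+14,\qquad c=K^2L^4,\qquad \rho=\frac1{\sqrt c},\qquad \kappa=\frac\rho{L^3}. \]
Note that $16\leq L\leq16T$. Let $N$ be the largest multiple of $4$ with $2cLN\leq n$. If $\alpha$ is small enough, then $N=\Omega(n/L^5)$. We use $L$ \emph{groups} $I_1,\dots,I_L$ of $N$ blocks each. The remaining elements are paired into two-element circuits and added as direct summands. These summands are known to the algorithm and have marginals $1/2$, so we ignore them.

\subsection{Public and Secret Centers}

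Let $a$ be an integer median of $|x|$ for $x\sim\pi$. Chebyshev's inequality gives $a\leq\sqrt c$. Since $\pi(x)\leq\rho\leq1/256$, we also have $a\geq1$ and
\begin{equation}\label{eq:median}
\pi(|x|\leq a)\geq\tfrac12,\qquad \pi(a<|x|\leq2\sqrt c)\geq\tfrac12-2\rho-\tfrac18\geq\tfrac14.
\end{equation}
A \emph{labeling} gives every block a label $\xi_i\in\{0,1\}$, with $N/2$ blocks of each label in each group. Define public centers $p_1,\dots,p_{L+1}$ and secret centers $q_1,\dots,q_L$ by the following table.
\[
\begin{array}{c|cccc}
 & i\in I_1\cup\dots\cup I_{r-1} & i\in I_r & i\in I_{r+1} & i\in I_{r+2}\cup\dots\cup I_L\\ \hline
p_r & a+1 & a & a-1 & a-1\\
q_r & a+1 & a+\xi_i & a-\xi_i & a-1\\
p_{r+1} & a+1 & a+1 & a & a-1
\end{array}
\]
Then $0\leq p_1\leq q_1\leq p_2\leq\dots\leq q_L\leq p_{L+1}$. These vectors and their negatives form a chain $\mathcal W$ of $4L+2$ centers. Two statistics measure the correlation of a set with the labels of group $r$:
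\[ A_r(S)=\sum_{i\in I_r}(2\xi_i-1)\1[u_i(S)>a],\qquad B_r(S)=\sum_{i\in I_r}(2\xi_i-1)\1[u_i(S)\geq a]. \]
For every set $S$ and every $r<L$ we have the identity
\begin{equation}\label{eq:identity}
d_{q_r}(S)-\tfrac12\big(d_{p_r}(S)+d_{p_{r+1}}(S)\big)=B_{r+1}(S)-A_r(S).
\end{equation}
Indeed, a block of $I_r$ contributes $(\xi_i-\frac12)(1-2\cdot\1[u_i>a])$ to the left side, a block of $I_{r+1}$ contributes $(\xi_i-\frac12)(2\cdot\1[u_i\geq a]-1)$, and the other blocks contribute nothing. The constant terms cancel because the labels are balanced.

\subsection{Choosing the Radii}

We first specify the product distribution that a random basis should resemble, and then fit the radii to it. Let $\lambda_r=\kappa r^2$ and $\Lambda=\sum_{r=1}^L\lambda_r\leq\rho$. Define a distribution on all subsets of $E$ by
\[ \nu(S)\propto\exp\Big(-\frac12\sum_{r=1}^L\lambda_r\big(d_{q_r}(S)+d_{-q_r}(S)\big)\Big). \]
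For $w\geq0$ we have $\frac12(|x-w|+|x+w|)=\max\{|x|,w\}$. So the $u_i$ are independent and symmetric under $\nu$, and a block $i$ in group $r$ with label $\xi$ has law
\[ \nu_{r,\xi}(x)\propto\pi(x)\exp\Big(-\sum_{j=1}^L\lambda_j\max\{|x|,q_{j,i}\}\Big). \]

\begin{lemma}\label{lem:means}
If $K$ is a large enough constant, there is $g=\Theta(N\kappa)$ such that for all $r\in[L]$, both $\E_\nu A_r$ and $\E_\nu B_r$ are within $g/4$ of $(2r-1)g$.
\end{lemma}
\begin{proof}
In this proof the implied constants do not depend on $K$. Let $\nu_*(x)\propto\pi(x)e^{-\Lambda\max\{|x|,a\}}$. The exponential factor is at most $1$, and it is at least $e^{-2}$ when $|x|\leq2\sqrt c$. By \eqref{eq:median},
\[ \nu_*(x)=O(\rho),\qquad v:=\nu_*(|x|>a)\,\nu_*(|x|\leq a)\geq e^{-4}/8. \]
Since $|q_{j,i}-a|\leq1$ and $\Lambda\leq\rho$, we have $\nu_{r,0}(x)=(1+O(\rho))\nu_*(x)$. Let $f_>$ and $f_\geq$ be the indicators of $|x|>a$ and $|x|\geq a$. They differ with probability $O(\rho)$, so under $\nu_{r,0}$ their variances and their covariance all equal $v+O(\rho)$.

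A label in group $r$ affects only $q_{r-1}$ and $q_r$. From the table, with $\lambda_0=0$,
\[ \nu_{r,1}\propto\nu_{r,0}\,e^{\phi},\qquad \phi=\lambda_rf_>-\lambda_{r-1}f_\geq. \]
Here $|\phi|\leq\lambda_L\leq\rho$. For $f\in\{f_>,f_\geq\}$ it follows that
\begin{align*}
\E_{\nu_{r,1}}f-\E_{\nu_{r,0}}f&=\Cov_{\nu_{r,0}}(f,\phi)+O(\lambda_L^2)\\
&=v(\lambda_r-\lambda_{r-1})+O(\rho\lambda_L)=\kappa\big(v(2r-1)+O(1/K)\big),
\end{align*}
where we used $\rho\lambda_L=\kappa\rho L^2=\kappa/K$. By symmetry of the laws, and because $a\geq1$, the means $\E_\nu A_r$ and $\E_\nu B_r$ are $N/4$ times these differences. Take $g=Nv\kappa/4$ and $K$ large.
\end{proof}

Fix such a $K$, and set $\tau=g^2/(8N)$. Then $\tau=\Omega(N\kappa^2)=\Omega(n/L^{15})$. By taking $\alpha$ small we ensure
\begin{equation}\label{eq:tau}
\tau\geq4\log Q\geq4\log n.
\end{equation}

\begin{lemma}\label{lem:radii}
There are integers $R_w=R_{-w}$, for $w\in\mathcal W$, such that
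\begin{enumerate}
\item[(a)] $R_{q_r}\geq\frac12(R_{p_r}+R_{p_{r+1}})+g$ for all $r<L$;
\item[(b)] with $\nu$-probability at least $e^{-L^2\tau/2}$, we have $|S|=k$ and $d_w(S)=R_w$ for all $w\in\mathcal W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Split the blocks into halves $J$ and $J'$, each with $N/4$ blocks of every label from every group. Identify $J'$ with $J$ by a bijection preserving groups and labels. Under $\nu$, the vectors $U=(u_i)_{i\in J}$ and $U'=(-u_i)_{i\in J'}$ are independent and identically distributed. Define the \emph{profile} of $U$ to be the list consisting of $\sum_iU_i$ and the numbers $y_w=\sum_{i\in J}|U_i-w_i|$ for $w\in\mathcal W$. There are at most $(n+1)^{4L+3}$ profiles. Call a profile \emph{good} if, for all $r<L$ and both choices of sign,
\[ y_{\pm q_r}-\tfrac12\big(y_{\pm p_r}+y_{\pm p_{r+1}}\big)\geq g/2. \]
Identity \eqref{eq:identity} also holds with all sums restricted to $J$, where the labels are still balanced. So for the plus sign, the left side is a sum of $N$ independent variables of range $1$. By Lemma~\ref{lem:means} its mean is at least $\frac12(2g-g/2)=3g/4$. By Lemma~\ref{lem:hoeffding}(a), the inequality fails with probability at most $e^{-\tau}$. The minus sign follows by symmetry. Since $2Le^{-\tau}\leq1/2$, some good profile has probability at least $\frac12(n+1)^{-4L-3}$.

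Fix this profile and let $R_w=y_w+y_{-w}$. Then (a) holds. If both $U$ and $U'$ have this profile, then $\sum_iu_i=0$ and $d_w=R_w$ for all $w$. This event has probability at least
\[ \tfrac14(n+1)^{-8L-6}\geq n^{-2L^2}\geq e^{-L^2\tau/2}, \]
by $L\geq16$ and \eqref{eq:tau}.
\end{proof}

Any two labelings differ by a permutation of the blocks within groups, and such permutations fix the public centers. So we can use the same radii for all labelings. By part (b), the radii have the required parity and the family $\Bc$ is nonempty.

For $t\in[L]$, let $M_t$ be the matroid given by Lemma~\ref{lem:matroid} for all the balls around $\pm p_r$, together with the balls around $\pm q_r$ for $r\geq t$. Our hard instance is $M_1$. We record three facts.
\begin{itemize}
\item $M_t$ depends only on the labels of groups $t,\dots,L$.
\item $Z(M_t)$ does not depend on the labeling.
\item Since $R_w=R_{-w}$, the complement of a basis of $M_t$ is a basis. Hence every marginal is exactly $1/2$.
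\end{itemize}

Call a set $S$ \emph{aligned} if $A_{L/2}(S)\geq Lg/2$. A random basis is aligned, although only the last secret ball is easy to detect.

\begin{lemma}\label{lem:aligned}
A uniformly random basis of $M_1$ is aligned with probability at least $1-e^{-L^2\tau/2}$.
\end{lemma}
\begin{proof}
The sets in the event of Lemma~\ref{lem:radii}(b) are bases of $M_1$, and they all have the same probability $\theta$ under $\nu$. So $Z(M_1)\,\theta\geq e^{-L^2\tau/2}$. Every basis $S$ has $d_{\pm q_r}(S)\leq R_{q_r}$ for all $r$, and therefore $\nu(S)\geq\theta$. Consequently
\[ \frac1{Z(M_1)}\leq e^{L^2\tau/2}\,\nu(S)\qquad\text{for every basis }S. \]
By Lemma~\ref{lem:means}, $\E_\nu A_{L/2}\geq(L-\frac54)g\geq\frac34Lg$. By Lemma~\ref{lem:hoeffding}(a), the sets that are not aligned have total $\nu$-probability at most $\exp(-2(Lg/4)^2/N)=e^{-L^2\tau}$. Summing the last display over the bases that are not aligned gives the claim.
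\end{proof}

\subsection{One Group per Round}

From now on the labeling is uniformly random, so different groups are labeled independently. By Lemma~\ref{lem:hoeffding}(b), every fixed set satisfies
\begin{equation}\label{eq:fixed}
\Prob[S\text{ is aligned}]\leq e^{-L^2\tau},
\end{equation}
where only the labels of group $L/2$ matter.

Call $S$ \emph{$t$-quiet} if $|A_r|\leq g/2$ and $|B_r|\leq g/2$ hold at both $S$ and $\bar S$, for all $r\leq t$.

\begin{lemma}\label{lem:quiet}
A $t$-quiet set has the same rank in $M_1,\dots,M_t$. A fixed set fails to be $t$-quiet with probability at most $8Le^{-\tau}$, taken over the labels of groups $1,\dots,t$.
\end{lemma}
\begin{proof}
Let $S$ be $t$-quiet and let $r<t$. Then $B_{r+1}(S)-A_r(S)\leq g$. By \eqref{eq:identity} and Lemma~\ref{lem:radii}(a),
\[ d_{q_r}(S)-R_{q_r}\leq\tfrac12\big(d_{p_r}(S)-R_{p_r}\big)+\tfrac12\big(d_{p_{r+1}}(S)-R_{p_{r+1}}\big). \]
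Applying this to $\bar S$ gives the same inequality for the negated centers. So the balls around $\pm q_r$ do not affect the maximum in Lemma~\ref{lem:matroid}. The second claim follows from Lemma~\ref{lem:hoeffding}(b) and a union bound over $4t$ statistics and two tails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix the coins of the algorithm. In a \emph{simulated run}, answer the queries of round $j$ according to $M_{L+1-j}$, and stop the algorithm if it attempts more than $Q$ queries or $T$ rounds. The queries of round $j$ are then independent of the labels of groups $1,\dots,L+1-j$. By Lemma~\ref{lem:quiet}, all queries of every round $j$ are $(L+1-j)$-quiet, except with total probability at most
\[ 8LQe^{-\tau}\leq Q^{-2}. \]
Here we used \eqref{eq:tau} and $8L\leq n\leq Q$. Put $M'=M_{L/2+1}$. Since $j\leq T\leq L/2$, outside the exceptional event the simulated run coincides with the true run on $M_1$ and also with the true run on $M'$, by induction on the rounds. This remains true after averaging over the coins.

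(a) The output of the simulated run is independent of the labels of group $L/2$. By \eqref{eq:fixed}, the output of the true run on $M_1$ is aligned with probability at most $Q^{-2}+e^{-L^2\tau}$. Fix a labeling for which this bound holds over the coins alone. By Lemma~\ref{lem:aligned}, the total variation distance is at least
\[ 1-e^{-L^2\tau/2}-e^{-L^2\tau}-Q^{-2}\geq1-1/Q. \]

(b) At least half of the bases of $M_1$ are aligned, and all of them are bases of $M'$. The matroid $M'$ does not depend on the labels of group $L/2$. Averaging over these labels and using \eqref{eq:fixed} gives
\[ \tfrac12Z(M_1)\leq e^{-L^2\tau}Z(M'). \]
Since $L^2\tau=\Omega(n/T^{13})$, for small $\alpha$ no number is within a factor of $\exp(\alpha n/T^{13})$ of both $Z(M_1)$ and $Z(M')$. The two runs produce the same output with probability at least $1-Q^{-2}$. So on one of the two matroids, for some labeling, the algorithm fails with probability at least $(1-Q^{-2})/2$.
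\end{proof}

\section{Linear Programming via Counting and Sampling}\label{sec:lp}

We now turn to explicit matroids. The following promise problem captures linear programming with inverse polynomial accuracy.

\begin{definition}
An instance of \GapLP{} consists of $C\in\Z^{m\times s}$, $b\in\Z^m$, and an integer $P$, written in unary, that bounds $m$, $s$, and the absolute values of all entries. It is \emph{feasible} if $Cy\leq b$ for some $y\in[-1,1]^s$. It is \emph{far} if $\max_j(Cy-b)_j\geq1/P$ for all $y\in\R^s$. The task is to distinguish these two cases.
\end{definition}

\begin{proposition}\label{prop:lp}
\GapLP{} reduces to each of the two tasks in Theorem~\ref{thm:binary} by a randomized reduction of polylogarithmic depth and polynomial work.
\end{proposition}

Increasing $P$ preserves both cases, so we assume that $P$ is large. In this section $o(\cdot)$ refers to $P\to\infty$. Let $N\geq P^{160}$ be a fixed power of $P$, and put
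\[ c=P^{60},\qquad \beta=1/\sqrt c=P^{-30},\qquad W=3P^{20},\qquad \Delta=NP^{-28}. \]
We use $2s$ \emph{classes} of $N$ blocks each, indexed by $h\in\{\pm1,\dots,\pm s\}$. The centers $w_0,\dots,w_m$ are constant on each class, and we write $w_{j,h}$ for the value on class $h$. Let $w_0=-W\1$ and $b_0=0$. For $j\in[m]$ and $h\in[s]$, let
\[ w_{j,h}=P^{18}(2Pj+C_{jh}),\qquad w_{j,-h}=P^{18}\cdot2Pj. \]
These centers form a chain, and their entries lie in $[-W,W]$.

The reference distribution for one block is
\[ \nu(x)=\frac1z\binom{2c}{c+x}e^{-\beta|x|}, \]
where $z$ normalizes. It is symmetric. Jensen's inequality gives $\E_\pi e^{-\beta|x|}\geq1/e$, so $\nu(x)\leq e\beta$. In particular,
\begin{equation}\label{eq:window}
\nu(|x|\leq W)=O(\beta W),\qquad \E_\nu|x|=\Omega(1/\beta).
\end{equation}
Let $R_j$ be an integer of the required parity within distance $2$ of
\[ N\Big(\sum_h\E_\nu|x-w_{j,h}|+P^3b_j+\frac{P^2}4\Big). \]
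By \eqref{eq:window}, $\E_\nu|x|$ is much larger than $W$ and $P^4$, so the numbers $\theta_j$ of Lemma~\ref{lem:binary} are nonnegative. They are also polynomially bounded. Let $\Bc$ be the family of this chain of balls, and put
\[ F=2sN\big(\log z+\beta\,\E_\nu|x|\big). \]
The radii, and $F$ up to an additive error of $1$, can be computed in polylogarithmic depth.

The \emph{type} of a set $S$ is the family of all sets that have, in every class, the same empirical distribution of the $u_i$ as $S$. A type is either contained in $\Bc$ or disjoint from it. Its size is an explicit product of multinomial and binomial coefficients. There are at most $(N+1)^{2s(2c+1)}=e^{o(\Delta)}$ types.

\begin{lemma}\label{lem:feasible}
If the instance is feasible, then some type of size at least $e^{F-o(\Delta)}$ consists of $k$-sets with $d_{w_j}\leq R_j-4|I|$ for all $j$.
\end{lemma}
\begin{proof}
Take a solution $y\in[-1,1]^s$ and extend it by $y_{-h}=-y_h$. With $\eta=P^{-15}$, define probability distributions
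\[ \nu_h(x)=\nu(x)\big(1-\eta y_h\sgn(x)\big). \]
Let $|w|\leq W$. The difference $|x-w|-|x|$ has absolute value at most $W$, and it equals $-w\sgn(x)$ when $|x|>W$. By the symmetry of $\nu$ and \eqref{eq:window},
\[ \E_{\nu_h}|x-w|=\E_\nu|x-w|+\eta y_hw+O(\eta\beta W^2). \]
The sum $\sum_h\eta y_hw_{j,h}$ equals $P^3(Cy)_j$ for $j\geq1$ and vanishes for $j=0$. In both cases it is at most $P^3b_j$. Since $s\eta\beta W^2=O(P^{-4})$,
\begin{equation}\label{eq:slack}
N\sum_h\E_{\nu_h}|x-w_{j,h}|\leq R_j-NP^2/4+O(N).
\end{equation}

For a distribution $\sigma$ on $\{-c,\dots,c\}$, define
\[ \Hc(\sigma)=\sum_x\sigma(x)\log\frac{\binom{2c}{c+x}}{\sigma(x)}=\log z+\beta\,\E_\sigma|x|-\KL(\sigma\,\|\,\nu). \]
We have $\E_{\nu_h}|x|=\E_\nu|x|$. Also $\KL(\nu_h\,\|\,\nu)\leq\E_\nu(\nu_h/\nu-1)^2\leq\eta^2$. Hence
\[ N\sum_h\Hc(\nu_h)\geq F-2sN\eta^2=F-O(NP^{-29}). \]

Round each $\nu_h$ to a distribution $\sigma_h$ with values in $\frac1N\Z$, changing each value by at most $1/N$ and preserving the symmetry $\sigma_{-h}(x)=\sigma_h(-x)$. By this symmetry, the sets of the resulting type have size $k$. Rounding changes the left side of \eqref{eq:slack} by $O(sc^2)=O(N)$. Since $|I|\leq2PN$, these sets satisfy $d_{w_j}\leq R_j-4|I|$. By Lemma~\ref{lem:types}, the logarithm of their number is at least $N\sum_h\Hc(\sigma_h)-O(sc\log N)$. Rounding changes $N\sum_h\Hc$ by $O(sc(c+\log N))$. All these errors are $o(\Delta)$.
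\end{proof}

\begin{lemma}\label{lem:far}
If the instance is far, then $|\Bc|\leq e^{F-\Delta/5}$.
\end{lemma}
\begin{proof}
By linear programming duality there is a probability vector $\lambda'$ on $[m]$ with $\sum_j\lambda'_jC_{jh}=0$ for all $h$ and $\sum_j\lambda'_jb_j\leq-1/P$. Then $\sum_j\lambda'_jw_j=t\1$ for some $0<t\leq W$. Mix in the index $0$ with weight $t/(t+W)\leq1/2$. This gives a probability vector $\lambda$ on $\{0,\dots,m\}$ with
\[ \sum_j\lambda_jw_j=0,\qquad \sum_j\lambda_jb_j\leq-\frac1{2P}. \]
Define $\psi_h(x)=\sum_j\lambda_j|x-w_{j,h}|-|x|$. This function vanishes for $|x|>W$, and $|\psi_h|\leq W$ everywhere. Using \eqref{eq:window} and $\beta W\leq1$,
\[ \log\E_\nu e^{-\beta\psi_h}\leq-\beta\,\E_\nu\psi_h+\beta^2\,\E_\nu\psi_h^2=-\beta\,\E_\nu\psi_h+O(\beta^3W^3). \]
Every $S\in\Bc$ satisfies $\sum_j\lambda_j(R_j-d_{w_j}(S))\geq0$. Therefore
\[ |\Bc|\leq\sum_{S\subseteq E}\exp\Big(\beta\sum_j\lambda_j\big(R_j-d_{w_j}(S)\big)\Big)=\exp\Big(\beta\sum_j\lambda_jR_j\Big)\prod_h\big(z\,\E_\nu e^{-\beta\psi_h}\big)^N. \]
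By the choice of the radii,
\[ \sum_j\lambda_jR_j\leq N\sum_h\big(\E_\nu|x|+\E_\nu\psi_h\big)-\frac{NP^2}4+2. \]
The terms $\E_\nu\psi_h$ cancel, leaving
\[ \log|\Bc|\leq F-\frac{\beta NP^2}4+O(sN\beta^3W^3)+2\beta=F-\frac\Delta4+O(NP^{-29}).\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lp}]
Generate the matrix $\Phi$ of Lemma~\ref{lem:binary}. If it has rank $k$, then all its bases belong to $\Bc$. So in the far case, either its rank is less than $k$, or it has at most $e^{F-\Delta/5}$ bases.

In the feasible case, the expected fraction of the type from Lemma~\ref{lem:feasible} that is independent in $\Phi$ is at least $1/5$. With probability at least $1/9$ the fraction is at least $1/10$. Call $\Phi$ \emph{good} if this happens. A good $\Phi$ has rank $k$ and at least $e^{F-o(\Delta)}$ bases.

\emph{Sampling.} Run the sampler on $\Phi$. Accept if its output lies in $\Bc$ and has a type of size at least $e^{F-\Delta/10}$. In the far case no such set exists. If $\Phi$ is good, the types below this size contain at most $e^{F-\Delta/10+o(\Delta)}$ sets in total, which is an $o(1)$ fraction of the number of bases. So a feasible instance is accepted with probability at least $\frac19(\frac12-o(1))$.

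\emph{Counting.} The matrix has $n=4csN\leq4P^{61}N$ columns. Choose the power $N$ so that also $N^\epsilon\geq P^{90}$. Then $n^{1-\epsilon}=o(\Delta)$. Lower the failure probability of the estimator to $1/100$ by taking a median. Accept if $\Phi$ has rank $k$ and the estimate is at least $e^{F-\Delta/10}$. A far instance is accepted with probability at most $1/100$, and a feasible one with probability at least $1/10$.

In both tests an additive error of $1$ in $F$ is harmless, and a constant number of parallel repetitions gives bounded error.
\end{proof}

\section{From Circuits to Linear Programs}\label{sec:circuits}

In the usual encoding of a circuit as a linear program, a small violation of the constraints can double at every gate, so that encoding does not give an instance of \GapLP. We instead use the linear program for the value of an interactive proof, in which violations only add up. The protocol is that of \cite{GKR15}; see also \cite{LFKN92,FL93}.

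\begin{proposition}\label{prop:circuit}
Every language in $\mathsf P$ reduces to \GapLP{} by a deterministic reduction of polylogarithmic depth and work $n^{O(\log n)}$.
\end{proposition}
\begin{proof}
On inputs of length $n$, the language is decided by a logspace-uniform layered circuit of NAND gates. It has $D=\operatorname{poly}(n)$ layers of $2^\ell$ gates each, where $2\leq\ell=O(\log n)$. Let $V_t:\{0,1\}^\ell\to\{0,1\}$ list the values in layer $t$. The input and constants give $V_0$, and the output is $V_D(0)$. Take a prime $p$ with $10\ell D\leq p\leq20\ell D$, and extend each $V_t$ multilinearly to $\F_p^\ell$. Let $\chi_t(z,x,y)$ be the multilinear extension of the indicator that gate $z$ of layer $t$ has first input $x$ and second input $y$. Then
\[ V_t(z)=\sum_{x,y\in\{0,1\}^\ell}f_{t,z}(x,y),\qquad f_{t,z}(x,y):=\chi_t(z,x,y)\big(1-V_{t-1}(x)V_{t-1}(y)\big), \]
because both sides are multilinear in $z$ and agree on $\{0,1\}^\ell$. The polynomial $f_{t,z}$ has degree at most $2$ in each of its $2\ell$ variables.

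\emph{Claims and moves.} Let $t\in[D]$, $z\in\F_p^\ell$, $v\in\F_p$, and $\zeta\in\F_p^i$ with $0\leq i\leq2\ell$. The \emph{claim} $(t,z,\zeta,v)$ asserts that the sum of $f_{t,z}(\zeta,\zeta')$ over $\zeta'\in\{0,1\}^{2\ell-i}$ equals $v$. For $i=0$ it asserts that $V_t(z)=v$. The assertions $V_0(z)=v$ are \emph{terminal} claims, and their truth can be computed directly. A \emph{move} from a nonterminal claim is a univariate polynomial $\phi$, and it has one successor for each $e\in\F_p$:
\begin{itemize}
\item If $i<2\ell$, then $\phi$ has degree at most $2$ and satisfies $\phi(0)+\phi(1)=v$. The successors are $(t,z,(\zeta,e),\phi(e))$.
\item If $i=2\ell$ and $\zeta=(x,y)$, then $\phi$ has degree at most $\ell$ and satisfies $\chi_t(z,x,y)(1-\phi(0)\phi(1))=v$. The successors are the claims $V_{t-1}((1-e)x+ey)=\phi(e)$.
\end{itemize}
In each case there is an honest polynomial, within the degree bound, that makes all successors true. It is a legal move exactly when the claim is true. So every move from a false claim differs from it, and has at most $2$, respectively $\ell$, true successors.

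Let $\operatorname{val}(\sigma)$ be the largest probability of reaching a true terminal claim from the claim $\sigma$, when a player chooses the moves and each $e$ is uniform. A nonterminal claim with no move has value $0$. A false claim has value at most $D(4\ell+\ell)/p\leq1/2$.

\emph{The linear program.} Use one variable $Y_\sigma$ per claim. Let $\sigma_0$ be the claim $V_D(0)=1$. The constraints are
\begin{align*}
Y_\sigma&\geq0&&\text{for every claim},\\
Y_\sigma&\geq1&&\text{for every true terminal claim},\\
pY_\sigma&\geq\textstyle\sum_eY_{\sigma(e)}&&\text{for every move from $\sigma$, with successors $\sigma(e)$},\\
2Y_{\sigma_0}&\leq1.
\end{align*}
If the output is $0$, then $Y=\operatorname{val}$ is a solution with entries in $[0,1]$. Suppose that the output is $1$, and that a real vector $Y$ violates no constraint by more than $\gamma\geq0$. Every play from $\sigma_0$ has $d=(2\ell+1)D$ moves. Induction along the honest moves gives $Y_{\sigma_0}\geq1-(d+1)\gamma$. Together with $2Y_{\sigma_0}\leq1+\gamma$, this forces $\gamma\geq1/(2d+3)$.

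There are $p^{O(\ell)}=n^{O(\log n)}$ claims and moves, and the coefficients are integers of absolute value at most $p$. Each constraint can be written down in polylogarithmic depth, by evaluating $\chi_t$ or $V_0$ as a sum of polynomially many products. So for a suitable $P=n^{O(\log n)}$ we obtain a \GapLP{} instance that is feasible if the output is $0$ and far if it is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
Compose Propositions~\ref{prop:circuit} and~\ref{prop:lp} with the assumed algorithm. The resulting matrices have quasi-polynomial size, so the total depth is polylogarithmic and the total work is quasi-polynomial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:codes}]
A set of erasures is correctable exactly when the corresponding columns of a parity check matrix are independent. So the assumed algorithm estimates the number of independent sets of a binary matroid within a factor of $2$. Given a binary matroid $M$ of rank $k$ on $n$ elements, replace every column by $n$ copies. The new matroid has $\sum_{S}n^{|S|}$ independent sets, where $S$ ranges over the independent sets of $M$. Every such $S$ lies in a basis, so this number is between $n^kZ(M)$ and $(n+1)^kZ(M)\leq e\,n^kZ(M)$. We obtain $Z(M)$ within a constant factor, and Theorem~\ref{thm:binary} applies.
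\end{proof}

\end{document}
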